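\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\alph{enumi})}}
\DeclareMathOperator{\capp}{cap}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newcommand{\cp}{\capp_p}
\newcommand{\Cp}{C_p}
\newcommand{\Np}{N^{1,p}}
\newcommand{\Nploc}{N^{1,p}_{\mathrm{loc}}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\s}{\sigma}
\newcommand{\eps}{\varepsilon}
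\renewcommand{\phi}{\varphi}
\newcommand{\setm}{\setminus}
\newcommand{\dmu}{\,d\mu}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\avg}[1]{\frac{1}{\mu(#1)}\int_{#1}}

\begin{document}

\title{The Cartan property and the Wiener criterion for minimizers and quasiminimizers on metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small\textbf{Abstract}.
We prove the full Cartan property and the Wiener criterion for the nonlinear potential theory based on upper gradients, in every complete metric space with a doubling measure and a $p$-Poincar\'e inequality, $1<p<\infty$. Both results are the case $Q=1$ of necessary and sufficient conditions for $Q$-quasiminimizers, in which the Wiener exponent $1/(p-1)$ becomes $\al/(p-1)$, where $Q=\al^p/(1+p(\al-1))$ and $\al\ge1$. We also identify the coarsest topology making all $Q$-quasisuperharmonic functions continuous. For $Q>1$ the results are new even in $\R^n$, where they show that boundary regularity depends on $Q$ and that the Kellogg property fails for quasiminimizers.}

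\section{Introduction}

Let $1<p<\infty$ and let $X$ be a complete metric space with a doubling measure $\mu$ and a $p$-Poincar\'e inequality. The purpose of this paper is to determine along which sets a superharmonic or quasisuperharmonic function on $X$ can be discontinuous, and which boundary points are regular for the corresponding Dirichlet problems. All these notions are defined through upper gradients.

Recall that $E\subset X$ is \emph{thin} at $x_0$ if
\begin{equation}\label{eq-thin}
\int_0^1\biggl(\frac{\cp(E\cap B(x_0,r),B(x_0,2r))}{\cp(B(x_0,r),B(x_0,2r))}\biggr)^{1/(p-1)}\frac{dr}{r}<\infty.
\end{equation}
In $\R^n$, a boundary point is regular for $p$-harmonic functions exactly when the complement is not thin there. This is due to Wiener~\cite{Wiener} for $p=2$. For other $p$, sufficiency is due to Maz'ya~\cite{Mazya}, and necessity to Lindqvist--Martio~\cite{LiMa} for $p>n-1$ and to Kilpel\"ainen--Mal\'y~\cite{KiMa} in general. The last paper also contains the \emph{Cartan property}: if $E$ is thin at $x_0\in\overline E\setm E$, then
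\begin{equation}\label{eq-Cartan}
u(x_0)<\liminf_{E\ni x\to x_0}u(x)
\end{equation}
for some superharmonic function $u$. Mikkonen~\cite{Mikkonen} treated weighted $\R^n$.

On metric spaces, the sufficiency part of the Wiener criterion was obtained by Bj\"orn--MacManus--Shanmugalingam~\cite{BMS} and J.~Bj\"orn~\cite{JBfine}. Bj\"orn--Bj\"orn--Latvala~\cite{BBL1} proved the \emph{weak} Cartan property, in which $u$ in \eqref{eq-Cartan} is the maximum of two superharmonic functions. If the energy is replaced by the one given by a Cheeger gradient, so that an equation is available, then the Wiener criterion and the Cartan property hold, see J.~Bj\"orn~\cite{JBMatsue} and Bj\"orn--Bj\"orn--Latvala~\cite{BBL2}. For upper gradients both have remained open, see \cite{BBL1}, \cite{BBL2} and Bj\"orn--Hansevi~\cite{BH}. Our first result settles them.

Throughout the paper, $\Om$ and $G$ denote nonempty bounded open sets whose complements have positive Sobolev capacity $\Cp$.

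\begin{thm}\label{thm-one}
\textup{(a)} Let $x_0\in G\cap(\overline E\setm E)$. Then $E$ is thin at $x_0$ if and only if there is a superharmonic function $u\ge0$ in $G$ such that
\begin{equation}\label{eq-Cartan-infty}
u(x_0)<\infty=\lim_{E\ni x\to x_0}u(x).
\end{equation}

\textup{(b)} A point $x_0\in\partial\Om$ is regular for $p$-harmonic functions if and only if $X\setm\Om$ is not thin at $x_0$.
\end{thm}

The same questions arise for the $Q$-quasiminimizers of Giaquinta--Giusti~\cite{GG}, which minimize the energy only up to a factor $Q\ge1$. For them the form of the Wiener criterion has not been known even in $\R^n$. Sufficient conditions of exponential type were given by Ziemer~\cite{Ziemer} and J.~Bj\"orn~\cite{JB02}, one of power type by DiBenedetto--Gianazza~\cite{DG}, and a necessary condition by J.~Bj\"orn~\cite{JBnec}. The closest result is that of J.~Bj\"orn~\cite{JBsharp}. Let $\al\ge1$ be the unique solution of
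\begin{equation}\label{eq-alpha}
Q=\frac{\al^p}{1+p(\al-1)}.
\end{equation}
She showed that in $\R^n$ a point is regular for $Q$-quasiminimizers if the Wiener integral diverges with some exponent strictly larger than $\al/(p-1)$, and that this exponent cannot be lowered below $\al/(p-1)$ in the underlying potential estimates.

We obtain the exact criterion, for every $Q$ and in every space $X$ as above. To state it, put
\[
\omega(r)=\biggl(\frac{r}{\mu(B(x_0,r))}\biggr)^{1/(p-1)}
\quad\text{and}\quad
\rho(r)=\int_r^1\omega(t)\,dt,\qquad 0<r\le1.
\]

\begin{deff}\label{def-thin}
Let $\al\ge1$. A set $E\subset X$ is \emph{$\al$-thin} at $x_0$ if $\Cp(E\cap B(x_0,r))\to0$ as $r\to0$, and
\begin{equation}\label{eq-althin}
\int_0^1\Cp(E\cap B(x_0,r))^{\al/(p-1)}\rho(r)^{\al-1}\omega(r)\,dr<\infty.
\end{equation}
A set $V$ is \emph{$\al$-finely open} if $X\setm V$ is $\al$-thin at every point of $V$.
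\end{deff}

The first condition is automatic if $\Cp(\{x_0\})=0$, and the second one if $\Cp(\{x_0\})>0$. We shall see that $1$-thin means thin. In unweighted $\R^n$, condition \eqref{eq-althin} reads
\begin{alignat*}{2}
\int_0^1\biggl(\frac{\cp(E\cap B(x_0,r),B(x_0,2r))}{r^{n-p}}\biggr)^{\al/(p-1)}\frac{dr}{r}&<\infty,&\quad&\text{if }p<n,\\
\int_0^1 C_n(E\cap B(x_0,r))^{\al/(n-1)}\Bigl(\log\frac1r\Bigr)^{\al-1}\frac{dr}{r}&<\infty,&&\text{if }p=n.
\end{alignat*}
In the following three theorems, $Q\ge1$ is arbitrary and $\al$ is given by \eqref{eq-alpha}.

\begin{thm}[Cartan property]\label{thm-Cartan}
For $x_0\in\overline E\setm E$ the following are equivalent:
\begin{enumerate}
\item $E$ is $\al$-thin at $x_0$;
\item \eqref{eq-Cartan} holds for some $Q$-quasisuperharmonic function $u$ in a neighbourhood of $x_0$;
\item in every $G\ni x_0$ there is a $Q$-quasisuperharmonic function $u\ge0$ satisfying \eqref{eq-Cartan-infty}.
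\end{enumerate}
\end{thm}

\begin{thm}[Wiener criterion]\label{thm-Wiener}
A point $x_0\in\partial\Om$ is regular for $Q$-quasiminimizers if and only if $X\setm\Om$ is not $\al$-thin at $x_0$.
\end{thm}

\begin{thm}\label{thm-top}
The $\al$-finely open sets form the coarsest topology in which all $Q$-quasisuperharmonic functions on open subsets of $X$ are continuous.
\end{thm}

The case $Q=1$ of Theorem~\ref{thm-top} is Theorem~1.1 in~\cite{BBL1}. For $Q>1$ the theory turns out to differ from the classical one already in Euclidean spaces.

\begin{cor}\label{cor-Rn}
Let $X$ be unweighted $\R^n$ and $1<p\le n$.
\begin{enumerate}
\item If $1\le Q<Q'$, then some $\Om$ has a boundary point which is regular for $Q$-quasiminimizers but not for $Q'$-quasiminimizers. Moreover, $Q'$-quasisuperharmonic functions need not be finely continuous.
\item There are $\Om$ and a compact set $E\subset\partial\Om$ with $\Cp(E)>0$ such that every point of $E$ is irregular for $Q$-quasiminimizers, for every $Q>1$.
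\end{enumerate}
\end{cor}

A.~Bj\"orn~\cite{ABkellogg} proved that each quasiminimizer attains its continuous boundary values outside a set of capacity zero. By~(b), this set cannot be chosen independently of the quasiminimizer.

The main difficulty is to construct $u$ in Theorem~\ref{thm-Cartan}\,(c) without any loss in $Q$ or in the exponent. We do so by minimizing
\[
\int (u-b)^{-p(1-1/\al)}g_u^p\dmu
\]
above an obstacle, where $b$ is a slowly varying radial function adapted to $E$. The chain rule for upper gradients yields a one-sided substitute for the Euler--Lagrange equation. One test function in it shows that the minimizer is $Q$-quasisuperharmonic, and another one starts an iteration of Kilpel\"ainen--Mal\'y type which bounds $u(x_0)$. No differentiable structure is used.

Sections~\ref{sect-prelim} and~\ref{sect-qsm} collect the background. In Section~\ref{sect-thin} we introduce a scale of balls around $x_0$, together with Sobolev and Hardy inequalities suited to it. Section~\ref{sect-est} contains the lower estimates for quasisuperminimizers, and Section~\ref{sect-Cartan} the construction and the proof of Theorem~\ref{thm-Cartan}. The remaining results are deduced in Section~\ref{sect-cons}.

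\section{Notation and preliminaries}\label{sect-prelim}

Our standing assumptions are those of \cite{BBL1}. Thus $(X,d)$ is complete and has more than one point, $\mu$ is a complete Borel measure with $0<\mu(2B)\le C\mu(B)<\infty$ for all balls $B$, and a $p$-Poincar\'e inequality holds. Then $X$ is proper and connected. Unless another source is given, the facts in this section can be found in Bj\"orn--Bj\"orn~\cite{BBbook}.

We write $g_u$ for the minimal $p$-weak upper gradient of $u$, and $\Np$ for the Newtonian space with norm $(\int(|u|^p+g_u^p)\dmu)^{1/p}$. The space $\Np_0(V)$ consists of the functions in $\Np(X)$ which vanish outside $V$. The two capacities are
\[
\Cp(E)=\inf_{u\in\Np(X)}\|u\|_{\Np(X)}^p
\quad\text{and}\quad
\cp(E,V)=\inf_{u\in\Np_0(V)}\int g_u^p\dmu,
\]
where in both cases $u\ge1$ on $E$, or equivalently q.e.\ on $E$. Here q.e.\ means outside a set with $\Cp=0$. Such a set is avoided by $p$-almost every curve. The capacity $\Cp$ is outer and countably subadditive. Newtonian functions are quasicontinuous, and an inequality between them which holds a.e.\ also holds q.e.

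The Friedrichs inequality $\int|u|^p\dmu\le C_\Om\int g_u^p\dmu$ holds for $u\in\Np_0(\Om)$. Moreover, there are $q>p$ and $\lambda\ge1$, fixed from now on, such that
\begin{equation}\label{eq-qp}
\biggl(\avg{B}|u-u_B|^q\dmu\biggr)^{1/q}\le Cr\biggl(\avg{\lambda B}g_u^p\dmu\biggr)^{1/p}
\end{equation}
for all $u\in\Np(X)$ and all balls $B$ of radius $r$, where $u_B$ is the mean value of $u$ over $B$.

We often use that $g_u=g_v$ a.e.\ on $\{u=v\}$, as well as the following \emph{chain rule}. Let $w$ be a locally Lipschitz function of $v_1,\dots,v_n\in\Nploc$. Assume that the domain is split into countably many measurable sets, on each of which $w=\Phi(v_1,\dots,v_n)$ for some $C^1$ function $\Phi$. We then call $w$ a \emph{piecewise $C^1$ function} of $v_1,\dots,v_n$, and write $w_{v_i}=\partial_i\Phi(v_1,\dots,v_n)$ on each of the sets. Then
\begin{equation}\label{eq-chain}
\sum_{i=1}^n|w_{v_i}|\,g_{v_i}\quad\text{is a $p$-weak upper gradient of }w.
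\end{equation}
Indeed, along $p$-almost every curve all these functions are absolutely continuous and $|v_i'|\le g_{v_i}$ a.e., so \eqref{eq-chain} follows from the chain rule on the real line.

\begin{lem}\label{lem-lsc}
\textup{(a)} If $v_i\in\Np_0(\Om)$ and $\sup_i\int g_{v_i}^p\dmu<\infty$, then a subsequence converges a.e.\ to some $v\in\Np_0(\Om)$, and suitable convex combinations of it converge to $v$ q.e.

\textup{(b)} Let $v_i$ be bounded in $\Np(\Om)$ and converge a.e.\ to $v\in\Np(\Om)$. If $a_i,a\ge0$ are measurable and $\liminf_i a_i\ge a$ a.e., then
\[
\int_\Om ag_v^p\dmu\le\liminf_{i\to\infty}\int_\Om a_ig_{v_i}^p\dmu.
\]
\end{lem}

\begin{proof}
Part (a) follows from the Friedrichs inequality, the Rellich theorem \cite[Theorem~8.1]{HaKo} and \cite[Lemma~6.2]{BBbook}. In (b) we may assume that $a$ is bounded and, replacing $a_i$ by $\min\{a_i,a\}$, that $a_i\to a$ boundedly. Pass to a subsequence which realizes the lower limit and for which $g_{v_i}\to g$ weakly in $L^p$. Then $g_v\le g$ a.e., by \cite[Lemma~6.2]{BBbook}, and $a_i^{1/p}g_{v_i}\to a^{1/p}g$ weakly in $L^p$.
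\end{proof}

The letters $c$ and $C$ denote positive constants, and $A\simeq B$ means that $cA\le B\le CA$. The numbers $Q$ and $\al$ are always related by \eqref{eq-alpha}, and we put
\begin{equation}\label{eq-m}
m=\frac{p-1}{\al}\quad\text{and}\quad\be=1-\frac1\al,
\qquad\text{so that}\quad p-m=\frac{\al^{p-1}}{Q}.
\end{equation}

\section{Quasisuperminimizers and quasisuperharmonic functions}\label{sect-qsm}

Let $V\subset X$ be open. A function $u\in\Nploc(V)$ is a \emph{$Q$-quasi\textup{(}super\textup{)}minimizer} in $V$ if
\begin{equation}\label{eq-qsm}
\int_{\{\phi\ne0\}}g_u^p\dmu\le Q\int_{\{\phi\ne0\}}g_{u+\phi}^p\dmu
\quad\text{for all (nonnegative) }\phi\in\Np_0(V).
\end{equation}
Put $u^*(x)=\lim_{r\to0}\essinf_{B(x,r)}u$. A function $u:V\to(-\infty,\infty]$ is \emph{$Q$-quasisuperharmonic} if it is not identically $\infty$ in any component, $u=u^*$, and $\min\{u,k\}$ is a $Q$-quasisuperminimizer for every $k\in\R$. For $Q=1$ these are exactly the superharmonic functions, see \cite[Chapter~9]{BBbook}.

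A point $x_0\in\partial\Om$ is \emph{regular for $Q$-quasiminimizers} if $\lim_{\Om\ni x\to x_0}u(x)=f(x_0)$ whenever $f\in\Np(X)$, $f|_{\partial\Om}$ is real-valued and continuous, and $u$ is a continuous $Q$-quasiminimizer in $\Om$ with $u-f\in\Np_0(\Om)$. For $Q=1$ this is the usual regularity for $p$-harmonic functions. The proof of Theorem~\ref{thm-Wiener} shows that it is enough to consider Lipschitz $f$.

We need the following interior results from Kinnunen--Shanmugalingam~\cite{KiSh} and Kinnunen--Martio~\cite{KiMar}. See Bj\"orn--Marola~\cite{BMarola} concerning the dilation constant.

\begin{thm}\label{thm-interior}
Quasisuperminimizers $u$ are locally essentially bounded from below and satisfy $u^*=u$ q.e. If $u$ is a quasiminimizer, then $u^*$ is continuous. Moreover, there are $s_0,C>0$ and $\Lambda\ge1$, depending only on $X$, $p$ and $Q$, such that for all balls $B$ and all $u\ge0$,
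\begin{alignat*}{2}
\esssup_Bu&\le C\biggl(\avg{2B}u^{s_0}\dmu\biggr)^{1/s_0}&\quad&\text{if $u$ is a $Q$-quasiminimizer in $2B$},\\
C\essinf_Bu&\ge\biggl(\avg{B}u^{s_0}\dmu\biggr)^{1/s_0}&&\text{if $u$ is a $Q$-quasisuperminimizer in $\Lambda B$}.
\end{alignat*}
\end{thm}

\section{Thin sets}\label{sect-thin}

Fix $x_0\in G$ and $0<R\le\min\{1,\frac14\diam X\}$ with $B(x_0,2R)\subset G$. From now on, constants may depend on $X$, $p$, $Q$, $x_0$, $G$ and $R$. By Bj\"orn--Bj\"orn--Lehrb\"ack~\cite{BBLeh},
\[
\cp(B(x_0,r),B(x_0,R))\simeq(\rho(r)-\rho(R))^{1-p},\qquad0<r\le\tfrac12R.
\]
A cutoff function and the Friedrichs inequality show that $\Cp(S)$, $\cp(S,B(x_0,R))$ and $\cp(S,G)$ are comparable for $S\subset B(x_0,\frac12R)$. Hence
\begin{equation}\label{eq-capball}
\Cp(B(x_0,r))\simeq\cp(B(x_0,r),G)\simeq\rho(r)^{1-p},\qquad0<r\le\tfrac12R.
\end{equation}
In particular, $\rho$ is bounded if and only if $\Cp(\{x_0\})>0$, and in that case \eqref{eq-althin} holds for all $E$. Note also that $\al$-thinness is a local property which is preserved by finite unions and unaffected by sets of capacity zero.

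\emph{In the rest of this section we assume that $\Cp(\{x_0\})=0$.} By the doubling property, $\omega(t)\simeq\omega(r)$ for $r\le t\le4r\le1$, and therefore
\begin{equation}\label{eq-rho}
r\omega(r)\le C\rho(r)\quad\text{and}\quad\rho(r)\le C\rho(2r),\qquad0<r\le\tfrac14.
\end{equation}
Let $r_0=\frac18R$, define $r_j$ by $\rho(r_j)=e^j\rho(r_0)$, and put $B_j=B(x_0,r_j)$, $j\ge0$. Let
\[
\tau(x)=\log\frac{\rho(d(x,x_0))}{\rho(r_0)}\quad\text{in }B_0,\qquad\tau=0\quad\text{in }X\setm B_0.
\]
Then $\tau(x_0)=\infty$, $B_j=\{\tau>j\}$, and $\tau$ is locally Lipschitz in $X\setm\{x_0\}$. We shall use the notation
\begin{gather*}
\s=g_\tau,\qquad d\nu=\s^p\dmu,\qquad\ka_j=e^{-(p-1)j},\\
A_j=\{j<\tau<j+1\},\qquad\eta_j=\min\{(\tau-j)_+,1\}.
\end{gather*}
The measure $\nu$ vanishes on each level set of $\tau$ and is thus carried by $\bigcup_{j\ge0}A_j$. Since $\int_{r_{j+1}}^{r_j}\rho^{\al-1}\omega\,dr\simeq e^{\al j}=\ka_j^{-1/m}$, a set $E$ is $\al$-thin at $x_0$ if and only if
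\begin{equation}\label{eq-sum}
\sum_{j=0}^\infty\biggl(\frac{\Cp(E\cap B_j)}{\ka_j}\biggr)^{1/m}<\infty.
\end{equation}

\begin{lem}\label{lem-Hardy}
For $j\ge0$ and $v\in\Np_0(G)$ we have $\nu(A_j)\simeq\ka_j$ and
\begin{align}
\biggl(\frac1{\ka_j}\int_{A_j}|v|^q\,d\nu\biggr)^{p/q}&\le\frac C{\ka_j}\int g_v^p\dmu,\label{eq-Sob}\\
\int|v|^p\,d\nu&\le C\int g_v^p\dmu.\label{eq-Hardy}
\end{align}
\end{lem}

\begin{proof}
Let $I=\int g_v^p\dmu$ and $B=B(x_0,t)$ with $t\le2r_0$. Take a $1/t$-Lipschitz function $\eta$ with $\chi_B\le\eta\le\chi_{2B}$. The function $v+\eta(v_{2B}-v)\in\Np_0(G)$ equals $v_{2B}$ on $B$ and has energy at most $CI$, by \eqref{eq-qp}. So \eqref{eq-capball} gives $|v_{2B}|^p\le C\rho(t)^{p-1}I$. As $t^p/\mu(B)=(t\omega(t))^{p-1}$, it follows from \eqref{eq-qp} and \eqref{eq-rho} that
\begin{equation}\label{eq-mean}
\biggl(\avg{B}|v|^q\dmu\biggr)^{p/q}\le C\rho(t)^{p-1}I.
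\end{equation}
For a.e.\ $x\in A_j$ we have, with $r=d(x,x_0)$,
\[
\s(x)^p\le C\frac{\omega(r)^p}{\rho(r)^p}\le C\ka_j\int_r^{2r}\frac{\omega(t)\,dt}{\rho(t)\mu(B(x_0,t))}.
\]
By Fubini's theorem, every measurable $F\ge0$ therefore satisfies
\[
\int_{A_j}F\,d\nu\le C\ka_j\int_{r_{j+1}}^{2r_j}\biggl(\avg{B(x_0,t)}F\dmu\biggr)\frac{\omega(t)}{\rho(t)}\,dt.
\]
On this interval $\rho^{p-1}\simeq1/\ka_j$, and the integral of $\omega/\rho$ is $\log(\rho(r_{j+1})/\rho(2r_j))\le C$. Taking $F=1$ and $F=|v|^q$ gives $\nu(A_j)\le C\ka_j$ and, by \eqref{eq-mean}, the inequality \eqref{eq-Sob}. Testing with $\eta_j$ shows that $\nu(A_j)\ge\cp(B_{j+1},G)\ge c\ka_j$.

It follows that
\[
\nu(\{|v|\ge1\})\le C\sum_{j=0}^\infty\ka_j\min\{1,(I/\ka_j)^{q/p}\}\le CI.
\]
Now \eqref{eq-Hardy} is obtained by Maz'ya's truncation argument: apply the last estimate to $\min\{(2^{-k}|v|-1)_+,1\}$, multiply by $2^{kp}$ and sum over $k\in\mathbf Z$.
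\end{proof}

\section{Capacitary estimates}\label{sect-est}

The goal of this section is the following theorem.

\begin{thm}\label{thm-level}
Let $u=u^*$ be a $Q$-quasisuperminimizer in a neighbourhood of $x_0$, and let $k>u(x_0)$. Then $\{u\ge k\}$ is $\al$-thin at $x_0$.
\end{thm}

We follow the scheme of J.~Bj\"orn~\cite{JBsharp}, which rests on an estimate by Martio for quasiminimizing potentials, see \cite[Theorem~3.1]{JBsharp}. The new ingredient is Lemma~\ref{lem-growth}, which reaches the endpoint exponent. The first lemma replaces the comparison principle and is a variant of Lemma~6.3 in A.~Bj\"orn--Martio~\cite{BMartio}.

\begin{lem}\label{lem-below}
Let $U\in\Np(\Om)$ be a $Q$-quasisuperminimizer in $\Om$. Let $\psi\le U$ q.e., and let $f\in\Np(\Om)$ satisfy $(f-U)_+\in\Np_0(\Om)$. If
\[
\cK=\{w:w-f\in\Np_0(\Om)\text{ and }w\ge\psi\text{ q.e.\ in }\Om\}
\]
is nonempty, then there is $h\in\cK$ such that $h\le U$ and
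\begin{equation}\label{eq-below}
\int_{\{h\ne w\}}g_h^p\dmu\le Q\int_{\{h\ne w\}}g_w^p\dmu\quad\text{for all }w\in\cK.
\end{equation}
\end{lem}

\begin{proof}
Let $a(x,t)=1$ if $t\le U(x)$, and $a(x,t)=Q$ otherwise. This is lower semicontinuous in $t$, so by Lemma~\ref{lem-lsc} the functional $\int_\Om a(x,w)g_w^p\dmu$ has a minimizer $h_0$ in $\cK$. Testing \eqref{eq-qsm} for $U$ with $(h_0-U)_+\in\Np_0(\Om)$ shows that $h=\min\{h_0,U\}\in\cK$ is also a minimizer. The integrands for $h$ and $w$ agree a.e.\ on $\{h=w\}$, and $1\le a\le Q$. This gives \eqref{eq-below}.
\end{proof}

\begin{lem}\label{lem-growth}
Let $h\in\Np_0(\Om)$ be a $Q$-quasisuperminimizer in $\Om$ with $0\le h\le1$, and let $\cE(t)=\int_{\{h<t\}}g_h^p\dmu$. Then
\[
\cE(a)\ge\frac{p(\al-1)}{\al^p-1}\,a^{p-m}\cE(1),\qquad0<a\le1,
\]
where the fraction is read as $1$ if $\al=1$.
\end{lem}

\begin{proof}
We may assume that $Q>1$, since the case $Q=1$ follows by letting $Q\to1$. The function $\cE$ is continuous, as $g_h=0$ a.e.\ on each level set of $h$. For $a\le t\le1$ put
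\[
T(t)=\al^pa^{-p\be}\cE(a)+\int_a^ts^{-p\be}\,d\cE(s)
\quad\text{and}\quad
M(t)=t^{p\be}T(t)-\cE(t).
\]
Let $\Phi(s)=t^\be\min\{a^{-\be}s,s^{1/\al}\}$ for $0\le s\le t$, and $\Phi(s)=s$ for $s\ge t$. If $t>a$, then $\Phi(s)>s$ on $(0,t)$, and \eqref{eq-qsm} with $\phi=\Phi(h)-h$ gives
\begin{equation}\label{eq-ET}
\cE(t)\le Q\al^{-p}t^{p\be}T(t).
\end{equation}
This is also true for $t=a$. Now $M$ is $C^1$ with $tM'(t)=p\be t^{p\be}T(t)$, and $1-Q\al^{-p}=p\be/(p-m)$. Thus \eqref{eq-ET} says that $tM'(t)\le(p-m)M(t)$, whence $M(a)\ge a^{p-m}M(1)$. Finally, $M(a)=(\al^p-1)\cE(a)$, while \eqref{eq-ET} yields $M(1)\ge(\al^p/Q-1)\cE(1)=p(\al-1)\cE(1)$.
\end{proof}

\begin{prop}\label{prop-lower}
Let $F\subset B=B(x_0,r)$ and $4\Lambda B\subset\Om$. If $U\in\Np(\Om)$ is a nonnegative $Q$-quasisuperminimizer in $\Om$ and $U\ge1$ on $F$, then
\[
\essinf_BU\ge c\biggl(\frac{\cp(F,\Om)}{\cp(3B,\Om)}\biggr)^{1/m},
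\]
where $c$ depends only on $X$, $p$ and $Q$.
\end{prop}

\begin{proof}
Let $h\le U$ be given by Lemma~\ref{lem-below} with $\psi=\chi_F$ and $f=0$. By \eqref{eq-below} and the Friedrichs inequality,
\begin{equation}\label{eq-max}
\text{if $w\in\cK$ and $g_w=0$ a.e.\ on $\{h\ne w\}$, then $h=w$ q.e.}
\end{equation}
In particular we may assume that $0\le h\le1$. By \eqref{eq-below}, $h$ is a $Q$-quasisuperminimizer in $\Om$ and a $Q$-quasiminimizer in $\Om\setm\overline B$. Let $a$ be the essential supremum of $h$ on $A=\{x:2r<d(x,x_0)<3r\}$. Theorem~\ref{thm-interior}, applied to the balls $B(x,\frac12r)$ with $x\in A$ and then to $4B$, shows that
\[
a\le C\biggl(\avg{4B}h^{s_0}\dmu\biggr)^{1/s_0}\le C\essinf_BU.
\]
It remains to bound $a$ from below, and we may assume that $a<1$.

Since $(h-a)_+=0$ q.e.\ in $A$, the function $w=h-(h-a)_+\chi_{X\setm3B}$ belongs to $\cK$. So $h\le a$ q.e.\ outside $3B$, by \eqref{eq-max}. Let $a<t\le1$, and let $\zeta\in\Np_0(\Om)$ equal $1$ on $3B$. Then $w=t\zeta+(h-t)_+$ agrees with $h$ q.e.\ on $\{h\ge t\}$ and belongs to $\cK$. Hence \eqref{eq-below} gives $\cE(t)\le Qt^p\int g_\zeta^p\dmu$. As $\cE(1)\ge\cp(F,\Om)$, Lemma~\ref{lem-growth} implies that
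\[
ct^{p-m}\cp(F,\Om)\le\cE(t)\le Qt^p\cp(3B,\Om).
\]
Divide by $t^{p-m}$ and let $t\to a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-level}]
Let $E=\{u\ge k\}$. Assume first that $\Cp(\{x_0\})>0$, and let $0<\eps<\Cp(\{x_0\})$. By quasicontinuity, the restriction of $u$ to the complement of some open set $V$ with $\Cp(V)<\eps$ is continuous. Since $x_0\notin V$, we get $E\cap B(x_0,r)\subset V$ for small $r$. Hence $E$ is $\al$-thin at $x_0$.

Now let $\Cp(\{x_0\})=0$. By \eqref{eq-rho} there is an integer $L$ such that $4\Lambda r_{j+L}\le r_{j+1}$ for all $j$. Then $\cp(3B_{j+L},B_j)\le\nu(A_j)\le C\ka_{j+L}$. For large $j$ the numbers $d_j=k-\inf_{B_j}u$ are finite, and they decrease to $k-u(x_0)>0$. Apply Proposition~\ref{prop-lower} with $\Om=B_j$, $B=B_{j+L}$, $F=E\cap B_{j+L}$ and $U=(u-\inf_{B_j}u)/d_j$. Since $\cp(F,B_j)\ge\cp(F,G)\ge c\,\Cp(F)$, we obtain
\[
\biggl(\frac{\Cp(E\cap B_{j+L})}{\ka_{j+L}}\biggr)^{1/m}\le C\,\frac{d_j-d_{j+L}}{d_j}\le C\,\frac{d_j-d_{j+L}}{k-u(x_0)}.
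\]
The right-hand side is summable in $j$, so \eqref{eq-sum} holds.
\end{proof}

\section{The Cartan property}\label{sect-Cartan}

In this section we prove the converse of Theorem~\ref{thm-level}.

\begin{thm}\label{thm-constr}
Let $E$ be $\al$-thin at $x_0\in G\setm E$. Then there is a $Q$-quasisuperharmonic function $u\ge0$ in $G$ such that $u(x_0)<\infty$ and, for every $k>0$,
\[
\min\{u,k\}\in\Np_0(G)\quad\text{and}\quad u\ge k\text{ on }E\cap B(x_0,r)\text{ for some }r>0.
\]
\end{thm}

Until the proof of this theorem, we assume that $\Cp(\{x_0\})=0$ and use the notation of Section~\ref{sect-thin}. We first replace the set $E$ by a function.

\begin{lem}\label{lem-f}
There is $f\in\Np_0(G)$ with $0\le f\le\tau$ such that
\begin{equation}\label{eq-Ij}
\sum_{j=-1}^\infty\Bigl(\frac{I_j}{\ka_j}\Bigr)^{1/m}<\infty,\quad\text{where }I_j=\int_{\{\tau>j\}}(g_f^p+f^p\s^p)\dmu,
\end{equation}
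and such that for every $k$ there is $j$ with $f\ge k$ in a neighbourhood of $E\cap B_j$.
\end{lem}

\begin{proof}
For $i\ge2$ let $c_i=\Cp(E\cap B_{i-2})/\ka_i+2^{-i}$. By \eqref{eq-sum} there are $M_i\nearrow\infty$ with $1\le M_i\le i$ and $\sum_i(M_i^pc_i)^{1/m}<\infty$. As $\Cp$ is outer, we can find $\zeta_i\in\Np_0(G)$ such that $0\le\zeta_i\le1$, $\zeta_i=1$ in a neighbourhood of $E\cap B_{i-2}$, and $\int g_{\zeta_i}^p\dmu\le Cc_i\ka_i$. Put
\[
f=\sum_{i=2}^\infty f_i,\qquad f_i=M_i\zeta_i(1-|\tau-i|)_+.
\]
Then $0\le f\le\tau$, and $f\ge M_n$ near each point of $E\cap B_{n+2}$, $n\ge2$. By \eqref{eq-Hardy}, $\int(g_{f_i}^p+f_i^p\s^p)\dmu\le CM_i^pc_i\ka_i$. So the series converges in $\Np_0(G)$, and since at most two terms are nonzero at each point,
\[
\frac{I_j}{\ka_j}\le C\sum_{i\ge j}M_i^pc_i\ka_{i-j}\le C\sup_{i\ge j}M_i^pc_i\ka_{i-j}^{1/2}.
\]
Raising this to the power $1/m$, bounding the supremum by a sum and summing over $j$ gives \eqref{eq-Ij}.
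\end{proof}

Let $N\ge2$ be a large integer, to be fixed below, and let $\de=1/N$. \emph{The constants $c$ and $C$ will be independent of $N$}, and we write $C_N$ for those which are not. For $t\in\R$ define
\begin{gather*}
K(t)=\sum_{i=-1}^\infty\biggl(\Bigl(\frac{I_i}{\ka_N^{1/2}\ka_i}\Bigr)^{1/m}+2^{-i}\biggr)e^{-\de|t-i|},\\
\ell(t)=\de\int_0^tK(s)\,ds,\qquad b(t)=\ell(t)-K(t).
\end{gather*}
These functions are $C^1$ between consecutive integers. By \eqref{eq-Ij} they are bounded, and in particular $\ell(\infty)<\infty$. Moreover,
\begin{equation}\label{eq-K}
K>0,\qquad|K'|\le\de K,\qquad|b'|\le2\de K,\qquad I_j\le\ka_N^{1/2}K(j)^m\ka_j.
\end{equation}
When $K$, $\ell$ and $b$ appear without an argument, they are evaluated at $\tau$ and regarded as functions on $X$. Consider the obstacle
\[
\psi=b+\max\{K,f^{p/m}\}\ge\ell\ge0,
\]
which vanishes outside $G$, and let
\[
\cA=\{u:u\ge\psi\text{ q.e.\ and }(1+u)^{1/\al}-1\in\Np_0(G)\},\qquad
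J(u)=\int(u-b)^{-p\be}g_u^p\dmu.
\]
Here $g_u:=\al(1+u)^\be g_{(1+u)^{1/\al}}$, which agrees a.e.\ on $\{u<k\}$ with the minimal $p$-weak upper gradient of $\min\{u,k\}\in\Np_0(G)$. For $Q=1$ this is an ordinary obstacle problem.

Since $f\le\tau$ and $I_j\le C\ka_j$, we have $f^ag_f\in L^p(X)$ for all $a\ge0$. Also $\s\in L^p(X)$. It follows that $\psi\in\Np_0(G)$, that $\psi\in\cA$, and that
\[
J(\psi)\le C\int(K^{1/\al}\s+f^{1/(p-1)}g_f)^p\dmu<\infty.
\]
As $u-b\le C_N(1+u)$, the functional $J$ controls the energy of $(1+u)^{1/\al}$. By Lemma~\ref{lem-lsc}\,(a), some minimizing sequence $u_i$ converges a.e.\ to a function $u\in\cA$. Applying Lemma~\ref{lem-lsc}\,(b) to $\min\{u_i,k\}$ with the weights $(u_i-b)^{-p\be}$, and letting $k\to\infty$, we see that $u$ minimizes $J$ in $\cA$. We fix this $u$ and put
\[
H=u-b\ge K\quad\text{and}\quad\Ga=\frac{g_u}{H},\qquad\text{so that}\quad J(u)=\int(H^{1/\al}\Ga)^p\dmu.
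\]
The next lemma takes the place of the Euler--Lagrange equation. In its applications, partial derivatives are taken with $u$, $v$ and $\tau$ as independent variables. Thus $H_u=1$ and $|H_\tau|\le2\de K$.

\begin{lem}\label{lem-EL}
Let $v\in\Np(X)$, and let $\theta$ be a piecewise $C^1$ function of $u$, $v$ and $\tau$ which vanishes outside $G$ and near $x_0$. Assume that $\theta$, $H\theta_u$, $\theta_v$ and $\theta_\tau$ are bounded, and that $u+tH^\be\theta\ge\psi$ q.e.\ for all small $t>0$. Then
\begin{equation}\label{eq-EL}
-\int H^{m+1}\theta_u\Ga^p\dmu\le\int H^m\Ga^{p-1}\Bigl(|\theta_v|g_v+\Bigl(|\theta_\tau|+2\de\frac KH|\theta|\Bigr)\s\Bigr)\dmu.
\end{equation}
\end{lem}

\begin{proof}
Let $\xi=H^\be\theta$. Outside any neighbourhood of $x_0$, $H$ is bounded away from zero. Hence $\xi/H$, $\xi_u$, $H^{-\be}\xi_v$ and $H^{-\be}\xi_\tau$ are bounded. For small $t>0$ we thus have $\frac12H\le H+t\xi\le2H$, and by \eqref{eq-chain},
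\[
g_t=(1+t\xi_u)g_u+t|\xi_v|g_v+t|\xi_\tau|\s
\]
is a $p$-weak upper gradient of $u+t\xi$. Since $H^{-\be}g_t\in L^p(X)$, we get $u+t\xi\in\cA$ and
\[
J(u)\le J(u+t\xi)\le\int(H+t\xi)^{-p\be}g_t^p\dmu,
\]
with equality at $t=0$. The $t$-derivative of the last integrand is dominated by a multiple of $(H^{-\be}g_u+g_v+\s)^p\in L^1(X)$. Differentiating at $t=0$ therefore gives
\[
0\le\int H^{-p\be}g_u^{p-1}\Bigl(\Bigl(\xi_u-\frac{\be\xi}{H}\Bigr)g_u+|\xi_v|g_v+|\xi_\tau|\s\Bigr)\dmu.
\]
Finally, $\xi_u-\be\xi/H=H^\be\theta_u$, $\xi_v=H^\be\theta_v$, $\xi_\tau=H^\be(\theta_\tau+\be\theta H_\tau/H)$ and $H^{-(p-1)\be}g_u^{p-1}=H^m\Ga^{p-1}$.
\end{proof}

It is known that equations with a gradient term of natural growth can produce quasiminimizers, see Martio~\cite{Martio}. Here we need the exact constant. If $b$ were constant, it would follow from a Picone type argument, corresponding to $\eps=0$ below. The factor $1+\eps$ creates a gain which pays for the variation of $b$.

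\begin{prop}\label{prop-qsm}
If $N$ is large enough, then $u_k=\min\{u,k\}$ is a $Q$-quasisuperminimizer in $G$ for every $k>0$.
\end{prop}

\begin{proof}
Let $0\le\phi\in\Np_0(G)$. Replacing $\phi$ by $\min\{\phi,k-u_k\}$ leaves the left-hand side of \eqref{eq-qsm} for $u_k$ unchanged and does not increase the right-hand side. So we may assume that $v:=u_k+\phi\le k$. Then $(1-\eta_n)\phi\to\phi$ in $\Np(X)$, because $\nu(A_n)\to0$, and we may also assume that $\phi=0$ near $x_0$. With $S=\{\phi>0\}=\{v>u\}$, we have to show that
\begin{equation}\label{eq-goal}
\int_Sg_u^p\dmu\le Q\int_Sg_v^p\dmu.
\end{equation}
For $Q=1$ this follows from $J(u)\le J(u+\phi)$. Assume therefore that $\al>1$.

We claim that there are $c_0,\eps_0\in(0,1)$, depending only on $p$ and $\al$, such that
\begin{equation}\label{eq-Young}
p(1+\eps)Y^{p-1}g\le(m+(m+1-c_0)\eps)Y^p+(\al^{p-1}-c_0\eps)g^p
\end{equation}
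for all $Y,g\ge0$ and $0\le\eps\le\eps_0$. By Young's inequality it suffices that
\[
\Bigl(\frac{m+(m+1-c_0)\eps}{p-1}\Bigr)^{p-1}(\al^{p-1}-c_0\eps)\ge(1+\eps)^p.
\]
Both sides equal $1$ at $\eps=0$. When $c_0=0$, their derivatives there are $p-1+\al$ and $p$, respectively. Since $\al>1$, the claim follows.

Now let
\[
\eps=\eps_0\frac KH,\qquad W=\max\{u,v\}-b=H+\phi,\qquad\theta=(1+\eps)H^{-m}(W^p-H^p)\ge0.
\]
The function $\theta$ vanishes outside $S$. On $S$ the functions $u$, $v$, $\tau$ and $1/H$ are bounded. Hence Lemma~\ref{lem-EL} applies and all the integrals below are finite. On $S$ we have $W=v-b$, $H\eps_u=-\eps$ and $|\eps_\tau|\le3\de\eps$. As $m\le p-1$, we get
\begin{align*}
-H^{m+1}\theta_u&=(m+(m+1)\eps)W^p+(p-m+(p-m-1)\eps)H^p\\
&\ge(m+(m+1)\eps)W^p+(p-m)H^p,\\
H^m\theta_v&=p(1+\eps)W^{p-1},\\
H^m\Bigl(|\theta_\tau|+2\de\frac KH\theta\Bigr)&\le C\de\eps\bigl(W^p-H^p+H(W^{p-1}-H^{p-1})\bigr)\le C\de\eps W^{p-1}\phi.
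\end{align*}
Insert this into \eqref{eq-EL} and use \eqref{eq-Young} with $Y=W\Ga$ and $g=g_v$. The result is
\begin{equation}\label{eq-gain}
(p-m)\int_Sg_u^p\dmu+c_0\int_S\eps(Y^p+g_v^p)\dmu\le\al^{p-1}\int_Sg_v^p\dmu+C\de\int_S\eps Y^{p-1}\phi\s\dmu.
\end{equation}
The function $\eps^{1/p}\phi\in\Np_0(G)$ has the $p$-weak upper gradient
\[
\eps^{1/p}(g_v+g_u+\phi\Ga+3\de\phi\s)\chi_S=\eps^{1/p}(g_v+Y+3\de\phi\s)\chi_S.
\]
For small $\de$, the Hardy inequality \eqref{eq-Hardy} thus gives $\int_S\eps\phi^p\s^p\dmu\le C\int_S\eps(Y^p+g_v^p)\dmu$. Since $Y^{p-1}\phi\s\le Y^p+\phi^p\s^p$, the last term in \eqref{eq-gain} is absorbed by the second term on the left when $\de$ is small. As $\al^{p-1}/(p-m)=Q$, this proves \eqref{eq-goal}.
\end{proof}

The next proof is a version of the iteration in Kilpel\"ainen--Mal\'y~\cite{KiMa}. We have no Riesz measure, and use instead a test function which vanishes on the contact set.

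\begin{prop}\label{prop-finite}
If $N$ is large enough, then $u^*(x_0)\le\ell(\infty)<\infty$.
\end{prop}

\begin{proof}
As $q>p$, we can fix $0<\ga<\min\{1,m\}$ so small that
\[
s:=\frac{m-\ga}{p}\in(0,1)\quad\text{satisfies}\quad m+\ga(p-1)\le qs.
\]
For $j\ge-1$ let
\begin{gather*}
D_j=\ell(\max\{\tau,j+N\})-b,\qquad z_j=\frac H{D_j}=1+\frac{u-\ell(\max\{\tau,j+N\})}{D_j},\\
S_j=\{\tau>j\}\cap\{z_j>1\}\subset G,\qquad y_j=\frac1{\ka_j}\int_{S_j\cap A_j}z_j^{qs}\,d\nu.
\end{gather*}
Note that $y_{-1}=0$, since $A_{-1}$ is empty. We shall show that if $N$ is large and $y_j<\infty$, then
\begin{equation}\label{eq-rec}
y_{j+1}\le CN^q(y_j+\ka_N^{1/2})^{q/p},
\end{equation}
with $C$ independent of $j$ and $N$. Since $\ka_N$ decays exponentially and $q>p$, it then follows by induction that, for large $N$, we have $y_j\le\ka_N^{1/2}$ for all $j$. By Lemma~\ref{lem-Hardy}, again for large $N$,
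\[
\nu(S_j\cap A_j)\le\ka_N^{1/2}\ka_j<\nu(A_j),\qquad j\ge0.
\]
So $u\le\ell(j+N)<\ell(\infty)$ on a subset of $A_j$ of positive measure, for each $j\ge0$, which proves the proposition.

To prove \eqref{eq-rec}, fix $j$ and drop it from $D_j$, $z_j$, $S_j$ and $\eta_j$. By \eqref{eq-K}, $K$ varies at most by the factor $e$ on intervals of length $N$. Hence, on $S$,
\begin{equation}\label{eq-D}
K\le D\le4K,\qquad|D_\tau|\le2\de D,\qquad\frac{|z_\tau|}{z}\le2T,\quad\text{where }T=\frac{\de(z-1)+\chi_{B_{j+N}}}{z}.
\end{equation}

\emph{Step 1. A Caccioppoli inequality.} Let $P=f^pH^{-m}$, so that $P\le1$ q.e. For $n>j+N$ put
\[
Z=\max\{z^{-\ga},P\},\qquad\zeta=1-\eta_n,\qquad\theta=-(1-Z)_+\eta^p\zeta.
\]
Then $\theta=0$ outside $S$, while q.e.\ on $S$,
\[
|\theta|\le\min\Bigl\{1-\Bigl(\frac KH\Bigr)^\ga,1-\Bigl(\frac{f^{p/m}}H\Bigr)^m\Bigr\}\le C\,\frac{u-\psi}{H}.
\]
Since $1/H$ and $f$ are bounded where $\zeta>0$, Lemma~\ref{lem-EL} applies with $v=f$. Distinguishing the cases $Z=z^{-\ga}$ and $Z=P$, and using \eqref{eq-D} together with $\de(1-Z)K/H\le\de(1-1/z)/z\le z^{-\ga}T$, we find that on $S$,
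\begin{gather*}
-H\theta_u\ge\ga Z\eta^p\zeta,\qquad H^m|\theta_f|\le pf^{p-1}\eta^p\zeta,\\
\Bigl(|\theta_\tau|+2\de\frac KH|\theta|\Bigr)\s\le\bigl(C(P+z^{-\ga}T)\eta^p\zeta+p\eta^{p-1}\zeta\chi_{A_j}+\chi_{A_n}\bigr)\s
\end{gather*}
almost everywhere. Thus \eqref{eq-EL} yields
\begin{align*}
\int_SH^mZ\Ga^p\eta^p\zeta\dmu
&\le C\int_S\bigl((f\Ga)^{p-1}(g_f+f\s)+H^mz^{-\ga}\Ga^{p-1}T\s\bigr)\eta^p\zeta\dmu\\
&\quad+C\int_{S\cap A_j}H^m(\Ga\eta)^{p-1}\s\zeta\dmu+C\int_{A_n}H^m\Ga^{p-1}\s\dmu.
\end{align*}
The left-hand side is finite, because $m<p/\al$, $Z\le1$ and $1/H$ is bounded where $\zeta>0$. The last integral is at most $J(u)^{1-1/p}\nu(A_n)^{1/p}$, which tends to $0$ as $n\to\infty$. Since $f^p\le H^mZ$ and $z^{-\ga}\le Z$, Young's inequality lets us absorb the factors $\Ga^{p-1}$ in the other integrals into the left-hand side. Letting $n\to\infty$ and noting that $H^mz^{-\ga}=D^mz^{ps}$, we arrive at
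\begin{equation}\label{eq-Cacc}
\int_SD^m(z^s\Ga\eta)^p\dmu\le CI_j+C\int_SD^m(z^sT\eta)^p\,d\nu+C\int_{S\cap A_j}D^mz^{m+\ga(p-1)}\,d\nu.
\end{equation}

\emph{Step 2. An energy estimate.} Let $F=D^{m/p}(z^s-1)_+\eta$. By \eqref{eq-chain} and \eqref{eq-D}, it has the $p$-weak upper gradient
\[
g=C\bigl(D^{m/p}z^s(\Ga\eta+T\eta\s+\s\chi_{A_j})+\de F\s\bigr)\chi_S.
\]
For $z\ge1$ we have $z^{s-1}\le1$ and $z^{s-1}(z-1)\le(z^s-1)/s$. Hence, on $S$,
\[
D^m(z^sT\eta)^p\le C\de^pF^p+CK^m\chi_{B_{j+N}}.
\]
Since $m\de\le\frac12(p-1)$,
\[
\int_{B_{j+N}}K^m\,d\nu\le CK(j)^m\sum_{i=N}^\infty e^{m\de i}\ka_{j+i}\le CK(j)^m\ka_j\ka_N^{1/2}.
\]
Moreover, $D\simeq K(j)$ on $A_j$, and $ps\le m+\ga(p-1)\le qs$. Combining these estimates with \eqref{eq-Cacc} and the bound for $I_j$ in \eqref{eq-K} gives
\[
\int g^p\dmu\le C\de^p\int F^p\,d\nu+CK(j)^m\ka_j(y_j+\ka_N^{1/2}).
\]
As $s<1/\al$, we have $F\le H^sD^{\ga/p}\chi_S\le C_N(1+u)^{1/\al}\chi_G$. The last function belongs to $L^p(\mu)$, and by Lemma~\ref{lem-Hardy} also to $L^p(\nu)$. Thus $F\in\Np_0(G)$. For small $\de$, the Hardy inequality \eqref{eq-Hardy} now implies that
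\begin{equation}\label{eq-F}
\int g_F^p\dmu\le CK(j)^m\ka_j(y_j+\ka_N^{1/2}).
\end{equation}

\emph{Step 3. The recursion.} On $S_{j+1}\cap A_{j+1}$ we have $\eta=1$, $D\simeq D_{j+1}\simeq K(j)$ and
\[
z-1\ge\frac{\ell(j+N+1)-\ell(j+N)}{D}\ge\frac cN.
\]
On this set, therefore, $z_{j+1}^s\le Cz^s\le CN(z^s-1)\le CNK(j)^{-m/p}F$. The Sobolev inequality \eqref{eq-Sob} on $A_{j+1}$ and \eqref{eq-F} give \eqref{eq-rec}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-constr}]
If $\Cp(\{x_0\})=0$, fix $N$ so large that Propositions~\ref{prop-qsm} and~\ref{prop-finite} hold. By Theorem~\ref{thm-interior}, $u^*=u$ q.e.\ in $G$. Hence $u^*$ is $Q$-quasisuperharmonic in $G$, its truncations belong to $\Np_0(G)$, and $u^*(x_0)<\infty$. Since $u\ge f^{p/m}+\inf b$ a.e., the last property in Lemma~\ref{lem-f} shows that $u^*$ has the required behaviour on $E$.

If $\Cp(\{x_0\})>0$, we argue as in \cite[Proposition~6.3]{BBL1}. By Definition~\ref{def-thin}, there are $t_i>0$ and nonnegative $\zeta_i\in\Np_0(G)$ with $\|\zeta_i\|_{\Np(X)}\le2^{-i}$ and $\zeta_i=1$ in a neighbourhood of $E\cap B(x_0,t_i)$. Let $u$ minimize the energy among all functions in $\Np_0(G)$ which are q.e.\ at least $\sum_i\zeta_i$. Then $u^*$ is superharmonic in $G$, and $u^*\ge k$ on $E\cap B(x_0,\min_{i\le k}t_i)$ for $k=1,2,\dots$. It is finite q.e., and thus at $x_0$.
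\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-Cartan}]
The implication (a) $\Rightarrow$ (c) is Theorem~\ref{thm-constr}, and (c) $\Rightarrow$ (b) is trivial. For (b) $\Rightarrow$ (a), choose $k$ strictly between the two sides of \eqref{eq-Cartan} and apply Theorem~\ref{thm-level} to $\min\{u,k\}$.
\end{proof}

\section{Consequences of the Cartan property}\label{sect-cons}

\begin{proof}[Proof of Theorem~\ref{thm-Wiener}]
Assume first that $X\setm\Om$ is $\al$-thin at $x_0$. As $x_0\notin\Om$, this forces $\Cp(\{x_0\})=0$. By countable subadditivity, the complement of $G=\Om\cup B(x_0,t)$ has positive capacity for small $t$. Let $u$ be given by Theorem~\ref{thm-constr} for $E=X\setm(\Om\cup\{x_0\})$, let $k>u(x_0)$, and put $U=\min\{u/k,1\}\in\Np_0(G)$. Then $U^*(x_0)<1$, and $U=1$ q.e.\ in $B(x_0,r)\setm\Om$ for some $r>0$.

The Lipschitz function $f=(1-d(\,\cdot\,,x_0)/r)_+$ satisfies $f\le U$ q.e.\ outside $\Om$. Lemma~\ref{lem-below} with $\psi\equiv-\infty$ and Theorem~\ref{thm-interior} provide a continuous $Q$-quasiminimizer $h$ in $\Om$ with $h-f\in\Np_0(\Om)$ and $h\le U$ a.e. Since $U=1$ a.e.\ in $B(x_0,r)\setm\Om$, we conclude that
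\[
\liminf_{\Om\ni x\to x_0}h(x)\le U^*(x_0)<1=f(x_0).
\]
So $x_0$ is irregular.

Conversely, assume that $X\setm\Om$ is not $\al$-thin at $x_0$, and let $u$ and $f$ be as in the definition of regularity. Let $k<f(x_0)$ and choose a ball $B$ centred at $x_0$ with $f>k$ on $B\cap\partial\Om$. Put $U=\min\{u,k\}$ in $B\cap\Om$ and $U=k$ in $B\setm\Om$. Then $U\in\Np(B)$. If $0\le\phi\in\Np_0(B)$, then $\tilde\phi=\min\{\phi,k-U\}\in\Np_0(B\cap\Om)$ and
\[
\int_{\{\phi>0\}}g_U^p\dmu=\int_{\{\tilde\phi>0\}}g_u^p\dmu\le Q\int_{\{\tilde\phi>0\}}g_{u+\tilde\phi}^p\dmu\le Q\int_{\{\phi>0\}}g_{U+\phi}^p\dmu.
\]
Thus $U$ is a $Q$-quasisuperminimizer in $B$. As $U^*=k$ q.e.\ in $B\setm\Om$, Theorem~\ref{thm-level} shows that $U^*(x_0)\ge k$. Hence $\liminf_{\Om\ni x\to x_0}u(x)\ge k$. Letting $k\to f(x_0)$, and repeating the argument for $-u$ and $-f$, we see that $x_0$ is regular.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-one}]
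By Theorems~\ref{thm-Cartan} and~\ref{thm-Wiener}, it is enough to show that a set $E$ is thin at $x_0$ if and only if it is $1$-thin there. For small balls $B=B(x_0,r)$ we have
\[
\Cp(E\cap B)\le C\cp(E\cap B,2B)\quad\text{and}\quad\cp(B,2B)\le C\mu(B)r^{-p},
\]
see \cite[Section~2]{BBL1}. So \eqref{eq-thin} implies \eqref{eq-althin} with $\al=1$. It also implies that $\Cp(E\cap B(x_0,r))\to0$, by \cite[Lemma~6.2]{BBL1}.

Conversely, let $E$ be $1$-thin at $x_0$. If $x_0\in E$, then $\Cp(\{x_0\})=0$ and the point can be removed from $E$. We may thus assume that $x_0\in\overline E\setm E$. Theorem~\ref{thm-Cartan} gives a superharmonic function satisfying \eqref{eq-Cartan}. Superharmonic functions are finely continuous, by J.~Bj\"orn~\cite{JBfine} and Korte~\cite{Korte}, and hence $E$ is thin at $x_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-top}]
Subsets and finite unions of $\al$-thin sets are $\al$-thin, so the $\al$-finely open sets form a topology, which contains the open sets. If $u$ is $Q$-quasisuperharmonic in an open set, then $\{u>k\}$ is open, and $\{u<k\}$ is $\al$-finely open by Theorem~\ref{thm-level} applied to $\min\{u,k\}$.

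Conversely, let $V$ be $\al$-finely open and $x_0\in V$. Theorem~\ref{thm-constr} with $E=X\setm V$ provides a ball $B$, a $Q$-quasisuperharmonic function $u$ in $B$ and $k\in\R$ such that $x_0\in\{x\in B:u(x)<k\}\subset V$. So $V$ belongs to every topology which contains all such sublevel sets.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-Rn}]
(a) Let $\al<\al'$ correspond to $Q$ and $Q'$, and use the notation of Section~\ref{sect-thin} with $x_0=0$. By \eqref{eq-rho}, each $A_j$ contains a closed ball of radius comparable to $r_j$, and thus of capacity comparable to $\ka_j$. Shrinking it, we obtain a closed ball $F_j\subset A_j$ with $\Cp(F_j)\simeq j^{-(p-1)/\al}\ka_j$, $j\ge1$. The compact set $E=\{0\}\cup\bigcup_jF_j$ satisfies $\Cp(E\cap B_j)\simeq j^{-(p-1)/\al}\ka_j$. By \eqref{eq-sum} it is $\al'$-thin at $0$, but neither $\al$-thin nor $1$-thin. Now apply Theorem~\ref{thm-Wiener} to $\Om=B(0,1)\setm E$, and Theorem~\ref{thm-Cartan} to $E\setm\{0\}$.

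(b) In $\R^n$ the function $\rho$ does not depend on $x_0$. For $k\ge k_0$, with $k_0$ large, define $l_k$ by $\rho(l_k)=2^{nk/(p-1)}k^{-2}$. Then $l_{k+1}/l_k$ tends to $2^{-n/(n-p)}$ if $p<n$, and to $0$ if $p=n$, so we may assume that $l_{k+1}<\frac12l_k$. Let $E$ be the Cantor set obtained from a closed cube of side $l_{k_0}$ by successively replacing each cube of side $l_k$ by its $2^n$ corner cubes of side $l_{k+1}$. By Adams--Hedberg~\cite[Theorem~5.3.2]{AdHe}, such a set has positive capacity if and only if $\sum_k2^{-nk/(p-1)}\rho(l_k)<\infty$. Hence $\Cp(E)>0$.

Let $E'$ be the part of $E$ in one of the cubes of side $l_k$. For $i\ge k$, let $\phi_i$ be the continuous function which is $1$ where $\dist(\,\cdot\,,E')\le l_{i+1}$, is $0$ where $\dist(\,\cdot\,,E')\ge l_i$, and is affine in $\rho(\dist(\,\cdot\,,E'))$ in between. For $t\ge l_{i+1}$, the $t$-neighbourhood of $E'$ has measure at most $C2^{n(i-k)}t^n$. Since $\omega(t)^pt^n\simeq t\omega(t)$ and $\rho(l_{i+1})-\rho(l_i)\simeq\rho(l_i)$, summing over dyadic values of $t$ gives
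\[
\int|\nabla\phi_i|^p\,dx\le C2^{n(i-k)}\rho(l_i)^{1-p}\le C\rho(l_k)^{1-p},\qquad k\le i<2k.
\]
The gradients of these $k$ functions live on disjoint sets. Testing with their mean therefore shows that $\Cp(E')\le C(k\rho(l_k))^{1-p}$. A ball of radius $l_k$ meets a bounded number of the cubes of side $l_k$. So for every $x_0\in E$, the part of the integral \eqref{eq-althin} over $(l_{k+1},l_k)$ is at most $Ck^{-\al}$. Thus $E$ is $\al$-thin at each of its points, for every $\al>1$. It remains to apply Theorem~\ref{thm-Wiener} to $\Om=B\setm E$, where $B\supset E$ is an open ball.
\end{proof}

\end{document}
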